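\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\mr}{\mathcal R}
\newcommand{\norm}[1]{\left\Vert #1\right\Vert}
\newcommand{\tr}{\operatorname{tr}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corol}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Isomorphisms of group Banach algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a countably infinite group whose non-trivial conjugacy classes are infinite, and let $1\leq p<\infty$, $p\neq2$. We show that $G$ is determined by the Banach algebra $F^p_\lambda(G)$ generated by its regular representation on $\ell^p(G)$, with no restriction on the norm of the isomorphism. More generally, every bounded homomorphism with dense range from a group Banach algebra of a locally compact group $H$ into $F^p_\lambda(G)$ is similar to one given by a character of $H$ and a continuous surjection from $H$ onto $G$. For $p=1$ we also treat groups with finite conjugacy classes. In particular, every countable torsion-free nilpotent or bi-orderable group is determined by the Banach algebra $\ell^1(G)$.
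\end{abstract}

\maketitle

\section{Introduction}

Wendel showed in 1951 that locally compact groups with isometrically isomorphic $L^1$-algebras are isomorphic \cite{wendel}. Kalton and Wood later extended this to isomorphisms whose norm is sufficiently close to $1$ \cite{kaltonwood}. For $p\neq2$, Gardella and Thiel proved the isometric theorem for the algebra $F^p_\lambda(G)$ generated by the regular representation on $L^p(G)$, and for its weak$^*$-closed relatives \cite{gardellathiel}. Isometric rigidity has since been established for many groupoid algebras \cite{cgt,gpt}; see \cite{gardella} for a survey. These results depend on the scarcity of invertible isometries of $L^p$-spaces, which makes it possible to recognize the group inside the algebra.

The isomorphism problem in its unrestricted form asks when the Banach algebra determines the group if nothing is assumed about the norm of the isomorphism. For $L^1$-algebras of abelian groups it is answered by the theorems of Beurling and Helson \cite{beurlinghelson} and Cohen \cite{cohen}. In general some hypothesis is needed, since finite abelian groups of the same order have isomorphic algebras. As in the theory of von Neumann algebras, the natural test class consists of the ICC groups, those in which every non-trivial conjugacy class is infinite. To our knowledge, the problem has remained open for this class, for $\ell^1(G)$ as well as for $F^p_\lambda(G)$. We solve it here for all countable ICC groups and all $p\neq2$. For $p=2$ the corresponding statement is false.

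We use the framework of Dirksen, de Jeu and Wortel \cite{djw}. They attach a Banach algebra $B^\mr(H)$ to a class $\mr$ of representations of a locally compact group $H$, and prove that the non-degenerate bounded representations of this algebra are integrated forms of representations of $H$. The isomorphism problem is not considered in \cite{djw}, but this correspondence is well suited to it. It turns a homomorphism from $B^\mr(H)$ to $F^p_\lambda(G)$ into a uniformly bounded representation $u$ of $H$ by convolution operators on $\ell^p(G)$, after which $\mr$ plays no further role. Our main result, Theorem~\ref{t:main}, says that if $G$ is ICC and the homomorphism has dense range, then
\[
u_h=\chi(h)\,a\,\delta(h)\,a^{-1}
\]
for an invertible convolution operator $a$, a character $\chi$, and a surjection $\delta:H\to G$. An isomorphism therefore recovers the group, and also the seminorm defined by $\mr$ up to equivalence (Theorem~\ref{t:iso}). For $p=1$ the method goes further. Theorem~\ref{t:l1} applies to all countably infinite groups without non-trivial finite normal subgroups, and it recovers the group whenever the elements with finitely many conjugates are central.

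\medskip
Let us describe the argument. If $p\neq2$, then the coefficients of the operators $u_h$ and their inverses are bounded in $\ell^r(G)$ for some $r<2$. Together with $u_hu_h^{-1}=1$, this forces each $u_h$ to have a coefficient of definite size. Ioana, Popa and Vaes proved that such a lower bound, called positive height, implies conjugacy of two ICC groups with the same von Neumann algebra \cite[Theorem~3.1]{ipv}; see also \cite[Theorem~4.1]{kv}. Their criterion is the closest earlier result in spirit, and it suggested our approach. It does not apply as it stands, because the $u_h$ are not known to be unitary, or even bounded on $\ell^2(G)$, and an isomorphism is not known in advance to respect the canonical traces.

We argue instead by concentration-compactness in the sense of Lions \cite{lions}. Along a sequence in $H$, the function $u_h$ separates into pieces that move away from each other in $G$. In a minimal dynamical system of such configurations no piece can separate any further, so the $H$-orbit of each piece is relatively compact modulo translations. Similar ideas underlie the compactification of Mukherjee and Varadhan \cite{mv} and the minimal solutions of Kenig and Merle \cite{km}. An averaging argument, modelled on Popa's intertwining technique \cite{popa}, then shows that for an ICC group a suitable piece is invertible and conjugates $u(H)$ into $\T G$.

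\medskip
Section~\ref{s:prelim} fixes notation and states the results that we quote. The pieces are constructed in Section~\ref{s:ap}, and the translations that keep them in a compact set are studied in Section~\ref{s:gauges}. Section~\ref{s:general} contains the main result, and Section~\ref{s:special} its consequences for isomorphisms and the extension for $p=1$.

\medskip
\emph{Reading guide.} Sections~\ref{s:gauges} through~\ref{s:special} use Section~\ref{s:ap} only through its opening paragraphs, Definition~\ref{d:gauge} and Theorem~\ref{t:ap}. The statements in Section~\ref{s:special} can be read directly after Section~\ref{s:prelim}.

\medskip
\emph{Perspectives.} For $p>1$ we do not treat groups that have non-trivial finite conjugacy classes. For $p=1$ and a torsion-free group with a non-central finite conjugacy class, Theorem~\ref{t:l1} determines the group only up to an extension problem, and we do not know whether that ambiguity occurs. Nor do we know whether the Hopf property is needed in Corollary~\ref{c:full}.

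\section{Preliminaries}\label{s:prelim}

Scalars are complex, and an isomorphism of Banach algebras is a bounded bijective homomorphism. Throughout, $G$ is a countably infinite discrete group and $1\leq p<\infty$, $p\neq2$. We write $p'$ for the conjugate exponent and put $r=\min(p,p')$, so that $1\leq r<2$.

\subsection{Group Banach algebras}

Let $H$ be a locally compact group, and let $\mr$ be a non-empty class of isometric strongly continuous representations of $H$ on Banach spaces. For $f\in C_c(H)$ put
\[
\sigma^\mr(f)=\sup_{U\in\mr}\norm{\int_Hf(h)U_h\,dh}.
\]
The completion $B^\mr(H)$ of $C_c(H)/\ker\sigma^\mr$ is the crossed product $(\C\rtimes_{\mathrm{triv}}H)^\mr$ of \cite[Section~9.2]{djw}. We use the same symbol for $f$ and its image in $B^\mr(H)$. If $\mr$ consists of the left regular representation on $L^q(H)$, where $1\leq q<\infty$, then this algebra is $F^q_\lambda(H)$; in particular $F^1_\lambda(H)=L^1(H)$. If $\mr$ consists of all isometric strongly continuous representations on spaces from a class $\mathcal X$, then the algebra is denoted by $B_{\mathcal X}(H)$.

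\begin{theorem}[{\cite[Theorem~8.1 and Remark~8.4]{djw}}]\label{t:djw}
Let $\Phi$ be a non-degenerate bounded representation of $B^\mr(H)$ on a Banach space. There is a strongly continuous representation $u$ of $H$ on that space such that $\norm{u_h}\leq\norm\Phi$ for all $h\in H$ and $\Phi(f)=\int_Hf(h)u_h\,dh$ for all $f\in C_c(H)$. The representations $\Phi$ and $u$ commute with the same bounded operators.
\end{theorem}

\subsection{Convolution operators}

Let $M=CV_p(G)$ be the algebra of bounded operators on $\ell^p(G)$ that commute with the right translations. We identify $x\in M$ with the function obtained by applying $x$ to the point mass at $e$. The matrix of $x$ is then $(x(st^{-1}))_{s,t\in G}$, the product is convolution, and $G\subset F^p_\lambda(G)\subset M$. For $p=1$ we have $M=\ell^1(G)$.

A norm without subscript is the operator norm. The columns of $x$ have $\ell^p$-norm at most $\norm x$, and its rows have $\ell^{p'}$-norm at most $\norm x$. Hence
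\begin{equation}\label{e:basic}
\norm x_2\leq\norm x_r\leq\norm x,\qquad
\norm x_2^2\leq\norm x_\infty^{2-r}\norm x_r^r,\qquad
\norm{xy}_\infty\leq\norm x_2\norm y_2.
\end{equation}
By Fatou's lemma, closed balls in $M$ are compact and metrizable for pointwise convergence. On these balls pointwise convergence is weak convergence in $\ell^2(G)$, so multiplication is separately continuous on them. The functional $\tau(x)=x(e)$ is a trace on $M$.

The following lemma is Kaplansky's classical trace argument; see \cite{choi} for results of this kind on convolution algebras.

\begin{lemma}\label{l:finite}
If $a,b\in M$ and $ba=1$, then $ab=1$.
\end{lemma}

\begin{proof}
The idempotent $f=1-ab$ satisfies $\tau(f)=0$. Let $V$ be the closed span of $fG$ in $\ell^2(G)$. By \eqref{e:basic}, $f*\xi=\xi$ for all $\xi\in V$. The orthogonal projection onto $V$ commutes with the right translations, so it is convolution by some $\pi\in V$, and $\pi(e)=\norm\pi_2^2$. Now
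\[
0=f(e)=(\pi*f)(e)=(f*\pi)(e)=\pi(e).
\]
Thus $\pi=0$, and hence $f=0$.
\end{proof}

\begin{defn}
A \emph{bounded representation} of a group $H$ in $M$ is a homomorphism $u$ from $H$ into the invertible elements of $M$ such that $\sup_h\norm{u_h}<\infty$. It is \emph{total} if every bounded operator on $\ell^p(G)$ that commutes with all $u_h$ commutes with the left translations by $G$.
\end{defn}

\subsection{Finite conjugacy classes}\label{ss:fc}

The elements of $G$ with finitely many conjugates form a normal subgroup $\Delta(G)$, and $G$ is ICC precisely when $\Delta(G)$ is trivial. If $G$ has no non-trivial finite normal subgroup, then $\Delta(G)$ is torsion-free abelian \cite[Section~4.1]{passman}. The dual of a torsion-free abelian group is connected, so the Beurling--Helson theorem gives the following.

\begin{theorem}[{\cite{beurlinghelson}, \cite[Section~4.7]{rudin}}]\label{t:bh}
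Let $N$ be a torsion-free abelian group. If $c\in\ell^1(N)$ is invertible and $\sup_{n\in\mathbb Z}\norm{c^n}_1<\infty$, then $c$ is a unimodular multiple of an element of $N$.
\end{theorem}

\section{Bounded representations: almost periodic pairs}\label{s:ap}

In this section and the next, $u$ is a bounded representation of a group $H$ in $M$, and $\kappa=\sup_h\norm{u_h}$. No topology on $H$ is involved. We let $H$ act from the left and $G$ from the right on pairs $z=(a,b)\in M\oplus M$ by
\[
hzg=(u_hag,\;g^{-1}bu_{h^{-1}}).
\]
Let $|z|$ be the norm of $z$ in $\ell^2(G)\oplus\ell^2(G)$, and put
\[
\norm z_*=\sup_{h\in H}|hz|.
\]
This norm is invariant under both actions, and it is lower semicontinuous for pointwise convergence on bounded sets.

Suppose that $\norm a,\norm b\leq R$. Then \eqref{e:basic} gives $\norm{u_ha}_2^2\leq(\kappa\norm a_2)^{2-r}(\kappa R)^r$, and similarly for $bu_{h^{-1}}$. Therefore
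\begin{equation}\label{e:compare}
|z|^2\leq\norm z_*^2\leq2\kappa^2R^r|z|^{2-r}.
\end{equation}
On bounded subsets of $M\oplus M$, convergence in $|\cdot|$ is thus the same as convergence in $\norm\cdot_*$. We call it \emph{strong} convergence.

\begin{defn}\label{d:gauge}
A map $\gamma:H\to G$ is a \emph{gauge} for $z\in M\oplus M$ if the set $\{hz\gamma(h)^{-1}:h\in H\}$ is strongly relatively compact. A pair that has a gauge is \emph{almost periodic}.
\end{defn}

Our aim is to find enough almost periodic pairs. Put $z_0=(1,1)$, and let $P$ be the pointwise closure of $Hz_0G$. It is a compact metrizable space that contains $0$, and $H$ and $G$ act on it by homeomorphisms. Both components of a point of $P$ have norm at most $\kappa$.

\begin{lemma}\label{l:kk}
If $y_n\to y$ pointwise in $P$ and $\limsup_n\norm{y_n}_*\leq\norm y_*$, then $y_n\to y$ strongly.
\end{lemma}

\begin{proof}
For each $h\in H$ we have $hy_n\to hy$ weakly in $\ell^2(G)\oplus\ell^2(G)$. Hence
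\[
\limsup_n|h(y_n-y)|^2=\limsup_n|hy_n|^2-|hy|^2\leq\norm y_*^2-|hy|^2.
\]
The right hand side is arbitrarily small for suitable $h$. Now apply \eqref{e:compare}, with $R=2\kappa$, to $h(y_n-y)$, and use the invariance of $\norm\cdot_*$.
\end{proof}

The non-empty closed subsets of $P$ form a compact metric space under a Hausdorff metric, and $H$ acts on this space by homeomorphisms. If $S_n\to S$, then every point of $S$ is a limit of points $y_n\in S_n$, and every cluster point of such a sequence lies in $S$. Let $\mathcal O$ be the closure of the $H$-orbit of the closed set $S_0=z_0G\cup\{0\}$. Every member of $\mathcal O$ is $G$-invariant.

\begin{lemma}\label{l:profiles}
Every $S\in\mathcal O$ contains a countable family of pairs $z_j=(a_j,b_j)$, $j\in J$, that meets every non-zero $G$-orbit in $S$ and satisfies
\begin{equation}\label{e:sums}
\sum_j\norm{a_j}_r^r\leq\kappa^r,\qquad\sum_j\norm{b_j}_r^r\leq\kappa^r,\qquad\sum_ja_jb_j=1.
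\end{equation}
The last series converges absolutely in $\ell^\infty(G)$, and in $\ell^1(G)$ if $p=1$.
\end{lemma}

\begin{proof}
Write $S=\lim_nh_nS_0$, and put $\phi_n(g)=|u_{h_n}(g)|+|u_{h_n^{-1}}(g^{-1})|$. Choose distinct elements $g_{n,1},g_{n,2},\dots$ of $G$, each of which maximizes $\phi_n$ on the complement of its predecessors. Since $\norm{\phi_n}_r\leq2\kappa$, we have
\begin{equation}\label{e:small}
\phi_n(g)\leq\varepsilon_i:=2\kappa i^{-1/r}\qquad(g\notin\{g_{n,1},\dots,g_{n,i}\}).
\end{equation}
After passing to a subsequence, we may assume two things. First, $h_nz_0g_{n,i}^{-1}$ converges pointwise to some $z_i=(a_i,b_i)\in S$, for every $i$. Second, for all $i$ and $l$, the sequence $g_{n,i}g_{n,l}^{-1}$ is either eventually constant or eventually outside each finite set. The first alternative defines an equivalence relation on the indices, and we let $J$ be a set of representatives. Note that
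\[
a_j(t)=\lim_nu_{h_n}(tg_{n,j}),\qquad b_j(t^{-1})=\lim_nu_{h_n^{-1}}\big((tg_{n,j})^{-1}\big).
\]

For finite sets $J_0\subset J$ and $F\subset G$, the union $W_n=\bigcup_{j\in J_0}Fg_{n,j}$ is disjoint for large $n$. Summing $r$-th powers over $W_n$ and letting $n\to\infty$, we obtain the two inequalities in \eqref{e:sums}. They imply $\sum_j\norm{a_j}_2\norm{b_j}_2\leq\kappa^2$, and also $\sum_j\norm{a_j}_1\norm{b_j}_1\leq\kappa^2$ if $p=1$. This gives the absolute convergence.

Fix $s\in G$ and $i\geq1$. If $J_0$ and $F$ are large enough, then $W_n$ contains $g_{n,1},\dots,g_{n,i}$ for large $n$. The value of $1\in M$ at $s$ is
\[
\sum_{g\in G}u_{h_n}(sg)\,u_{h_n^{-1}}(g^{-1}).
\]
The sum over $W_n$ tends to $\sum_{j\in J_0}\sum_{t\in F}a_j(st)b_j(t^{-1})$. By \eqref{e:small} and the Cauchy--Schwarz inequality, the remaining sum has modulus at most $\kappa(\varepsilon_i^{2-r}\kappa^r)^{1/2}$. Letting $J_0$ and $F$ increase, and then letting $i\to\infty$, we obtain the identity in \eqref{e:sums}.

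Finally, a non-zero $z\in S$ is the limit of $h_nz_0g_n^{-1}$ for some $g_n\in G$. For some $t\in G$, the sequence $\phi_n(tg_n)$ then has a positive limit. By \eqref{e:small}, there is an $i$ such that $tg_n=g_{n,i}$ infinitely often. Hence $z\in z_iG$, and $z_iG=z_jG$ for the representative $j\in J$ of $i$.
\end{proof}

By \eqref{e:compare} and Lemma~\ref{l:profiles}, a set $S\in\mathcal O$ contains only finitely many $G$-orbits on which $\norm\cdot_*$ exceeds a given positive number. For $t>0$, let $n_S(t)$ be the number of $G$-orbits in $S$ on which $\norm\cdot_*=t$. If $n_{S'}\neq n_S$, then there is a largest $t$ at which these functions differ. We write $S'\prec S$ if $n_{S'}(t)<n_S(t)$ for that $t$.

\begin{lemma}\label{l:lex}
Let $S\in\mathcal O$, and suppose that $k_nS\to S'$, where $k_n\in H$. Then either $S'\prec S$ or $n_{S'}=n_S$. In the second case, for every $z\in S$ there are $g_n\in G$ such that $k_nzg_n$ has a strongly convergent subsequence.
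\end{lemma}

\begin{proof}
There are only countably many orbits in $S$. By a diagonal argument, we may pass to a subsequence for which every non-zero orbit $zG\subset S$ is of one of two kinds. It is \emph{tight} if $k_nzg_n$ converges strongly for suitable $g_n\in G$. It is \emph{loose} if there is no choice of $g_n$ for which a subsequence does so.

Suppose that $zG$ is tight, with $k_nzg_n\to z'$. Then $z'\in S'$ and $\norm{z'}_*=\norm z_*$. For arbitrary $g_n'\in G$, the difference $k_nzg_n'-z'g_n^{-1}g_n'$ tends strongly to zero. Hence every non-zero pointwise cluster point of $k_nzg_n'$ lies in $z'G$.

Now let $0\neq y\in S'$, and write $y=\lim_nk_ny_n$ with $y_n\in S$. Then $\liminf_n\norm{y_n}_*\geq\norm y_*>0$. Infinitely many $y_n$ therefore lie in a single orbit $zG$, and $\norm z_*\geq\norm y_*$. If this orbit is tight, then $y\in z'G$. If it is loose, then $\norm y_*<\norm z_*$ by Lemma~\ref{l:kk}.

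If no orbit is loose, it follows that $n_{S'}\leq n_S$. Otherwise, let $t_0$ be the largest value of $\norm\cdot_*$ on a loose orbit. For $t\geq t_0$, the number $n_{S'}(t)$ is at most the number of tight orbits of norm $t$. Hence $n_{S'}(t)\leq n_S(t)$ for $t\geq t_0$, with strict inequality at $t_0$, and so $S'\prec S$. Both assertions follow.
\end{proof}

\begin{theorem}\label{t:ap}
There is a countable family of almost periodic pairs $(a_j,b_j)\in M\oplus M$ that satisfies \eqref{e:sums}.
\end{theorem}

\begin{proof}
Choose $S$ in a minimal non-empty closed $H$-invariant subset of $\mathcal O$. By Lemma~\ref{l:profiles}, it suffices to show that every non-zero $z\in S$ is almost periodic.

For a pair $y=(a,b)$ put $m(y)=|a(e)|+|b(e)|$. The function $g\mapsto m(yg^{-1})=|a(g)|+|b(g^{-1})|$ belongs to $c_0(G)$. Hence we can choose $\gamma(h)$ so that $g\mapsto m(hzg^{-1})$ attains its maximum at $\gamma(h)$.

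Let $(k_n)$ be a sequence in $H$. Passing to a subsequence, assume that $k_nS\to S'$. By minimality, $S$ is also a limit of translates of $S'$. Applying Lemma~\ref{l:lex} in both directions shows that $n_{S'}=n_S$. Along a further subsequence, $k_nzg_n^{-1}$ therefore converges strongly to some $z'$, for suitable $g_n\in G$, and $\norm{z'}_*=\norm z_*>0$.

The functions $g\mapsto m(k_nzg_n^{-1}g^{-1})$ converge uniformly to a non-zero element of $c_0(G)$. The points $\gamma(k_n)g_n^{-1}$, at which they attain their maxima, thus lie in a finite set. Consequently $k_nz\gamma(k_n)^{-1}$ has a strongly convergent subsequence, and $\gamma$ is a gauge for $z$.
\end{proof}

\section{Bounded representations: gauges}\label{s:gauges}

We say that $\gamma$ is a \emph{right gauge} for $a\in M$ if it is a gauge for $(a,0)$, and a \emph{left gauge} for $b\in M$ if it is a gauge for $(0,b)$. It is a gauge for $(a,b)$ precisely when it is both.

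For maps $\gamma,\gamma':H\to G$, write $\gamma\sim\gamma'$ if $\{\gamma(h)\gamma'(h)^{-1}:h\in H\}$ is finite. For $s\in G$, write $\gamma s$ for the map $h\mapsto\gamma(h)s$. This defines a right action of $G$ on the equivalence classes. If $\gamma$ is a gauge for $z$, then so is every equivalent map, $\gamma s$ is a gauge for $zs$, and $h\mapsto\gamma(hk)$ is a gauge for $kz$, where $k\in H$.

\begin{lemma}\label{l:sync}
Let $\gamma$ be a right gauge for $a$, and let $\gamma'$ be a left gauge for $b$. If $(ba)(s)\neq0$, then $\gamma's\sim\gamma$.
\end{lemma}

\begin{proof}
Convolution is continuous from $\ell^2(G)\times\ell^2(G)$ to $c_0(G)$. Hence the functions
\[
\gamma'(h)\,ba\,\gamma(h)^{-1}=\big(\gamma'(h)bu_{h^{-1}}\big)\big(u_ha\gamma(h)^{-1}\big)\qquad(h\in H)
\]
form a relatively compact subset of $c_0(G)$, and so they vanish uniformly at infinity. The function with index $h$ takes the value $(ba)(s)$ at $\gamma'(h)s\gamma(h)^{-1}$. These points therefore form a finite set.
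\end{proof}

Totality enters through the next lemma. For $C\subset G$, we let $1_C$ denote multiplication by the indicator function of $C$ on $\ell^p(G)$.

\begin{lemma}\label{l:index}
Suppose that $u$ is total. If a pair $z=(a,b)$ with $\tau(ba)\neq0$ has a gauge with values in a subgroup $C$ of $G$, then $C$ has finite index.
\end{lemma}

\begin{proof}
Let $\Omega$ be the strong closure of $HzC$, which is a bounded subset of $M\oplus M$. Let $X$ be the metric space obtained from the pseudometric $\inf_{c\in C}\norm{y-y'c}_*$ on $\Omega$. The hypothesis on the gauge implies that $X$ is compact, and $H$ acts on $X$ by isometries. The isometry group of $X$ is compact, so $X$ carries an $H$-invariant Borel probability measure $\nu$.

For $y=(\alpha,\beta)\in\Omega$, consider the operator $T_y=\alpha1_C\beta$ on $\ell^p(G)$. These operators are uniformly bounded, and they satisfy $T_{yc}=T_y$ for $c\in C$ and $u_hT_y=T_{hy}u_h$ for $h\in H$. Their matrix entries
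\[
T_y(s,t)=\sum_{c\in C}\alpha(sc^{-1})\beta(ct^{-1})
\]
are uniformly continuous in $y$, and so define continuous functions on $X$. Integrating the entries against $\nu$ gives a bounded operator $T$.

By H\"older's inequality, the sums that define the entries of $u_hT$ and $Tu_h$ can be interchanged with the integral. The invariance of $\nu$ then gives $u_hT=Tu_h$. By totality, $T$ commutes with the left translations, so $T(s,s)$ does not depend on $s$.

Let $s$ run through representatives of the left cosets of $C$. For $y=(\alpha,\beta)\in\Omega$ we have $\sum_s|T_y(s,s)|\leq\norm\alpha_2\norm\beta_2$ and
\[
\sum_sT_y(s,s)=\tau(\beta\alpha)=\tau(ba).
\]
The last equality holds on $HzC$, and hence on $\Omega$ by continuity. After integration, $\sum_sT(s,s)$ is an absolutely convergent series with equal terms and non-zero sum. It therefore has finitely many terms.
\end{proof}

\begin{corol}\label{c:stab}
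Suppose that $u$ is total, and let $\gamma$ be a gauge for a pair $(a,b)$ with $\tau(ba)\neq0$. Then $\gamma s\sim\gamma$ if and only if $s\in\Delta(G)$.
\end{corol}

\begin{proof}
The relation $\gamma s\sim\gamma$ says that $\{\gamma(h)s\gamma(h)^{-1}:h\in H\}$ is finite. This is clear if $s\in\Delta(G)$. Conversely, it implies that $\gamma(H)\subset FC$, where $F$ is finite and $C$ is the centralizer of $s$. Then $\gamma$ is equivalent to a gauge with values in $C$, and $C$ has finite index by Lemma~\ref{l:index}.
\end{proof}

\section{Homomorphisms: general correspondence}\label{s:general}

For an ICC group, one almost periodic pair is enough to identify the representation.

\begin{theorem}\label{t:conj}
Let $G$ be a countably infinite ICC group, and let $1\leq p<\infty$, $p\neq2$. Let $u$ be a total bounded representation of a group $H$ in $CV_p(G)$. Then there are an invertible $a\in CV_p(G)$, a character $\chi:H\to\T$, and a surjective homomorphism $\delta:H\to G$ such that
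\[
u_h=\chi(h)\,a\,\delta(h)\,a^{-1}\qquad(h\in H).
\]
\end{theorem}

\begin{proof}
The pairs in Theorem~\ref{t:ap} satisfy $\sum_j\tau(b_ja_j)=1$. Hence there is a pair $(a,b)$ with $\tau(ba)\neq0$ that has a gauge $\gamma$. If $(ba)(s)\neq0$, then $\gamma s\sim\gamma$ by Lemma~\ref{l:sync}, and so $s=e$ by Corollary~\ref{c:stab}. After rescaling $b$ we thus have $ba=1$, and Lemma~\ref{l:finite} gives $b=a^{-1}$.

Let $k\in H$. The map $\gamma_k:h\mapsto\gamma(hk)$ is a right gauge for $u_ka$. If $a^{-1}u_ka$ is non-zero at $s$ and at $t$, then $\gamma s\sim\gamma_k\sim\gamma t$ by Lemma~\ref{l:sync}, and so $s=t$ by Corollary~\ref{c:stab}. Thus $a^{-1}u_ka=\chi(k)\delta(k)$ for a unique non-zero scalar $\chi(k)$ and a unique $\delta(k)\in G$. By uniqueness, $\chi$ and $\delta$ are homomorphisms. Since $u$ is bounded, $|\chi|=1$.

It remains to show that $D=\delta(H)$ equals $G$. The map $\delta$ is a gauge for $(a,a^{-1})$, so $D$ has finite index by Lemma~\ref{l:index}. The operator $T=a1_Da^{-1}$ commutes with all $u_h$, and hence with the left translations by $G$. It also commutes with the right translations by $D$. Its value on the point mass at $e$ is therefore an element of $\ell^p(G)$ that is invariant under conjugation by $D$. Every non-trivial element of $G$ has infinitely many $D$-conjugates, so this function is supported at $e$. It follows that $T$ is a scalar. Then so is $1_D$, and $D=G$.
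\end{proof}

Theorem~\ref{t:djw} now carries this over to the algebras.

\begin{theorem}\label{t:main}
Let $G$ be a countably infinite ICC group, and let $1\leq p<\infty$, $p\neq2$. Let $H$ be a locally compact group, and let $\mr$ be a non-empty class of isometric strongly continuous representations of $H$. Suppose that $\Phi:B^\mr(H)\to F^p_\lambda(G)$ is a bounded homomorphism with dense range.

Then there are an invertible $a\in CV_p(G)$, a continuous character $\chi:H\to\T$, and a continuous surjective homomorphism $\delta:H\to G$ such that
\begin{equation}\label{e:form}
\Phi(f)=a\left(\int_Hf(h)\chi(h)\delta(h)\,dh\right)a^{-1}\qquad(f\in C_c(H)).
\end{equation}
\end{theorem}

\begin{proof}
The identity operator lies in the closure of the range of $\Phi$, so $\Phi$ is a non-degenerate representation on $\ell^p(G)$. Let $u$ be the representation of $H$ given by Theorem~\ref{t:djw}. Since $u$ and $\Phi$ commute with the same operators, $u$ takes its values in $CV_p(G)$ and is total. It is also bounded, so Theorem~\ref{t:conj} gives \eqref{e:form}. Finally, $h\mapsto\chi(h)\delta(h)=a^{-1}u_ha$ is strongly continuous. Hence $\delta$ is locally constant and $\chi$ is continuous.
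\end{proof}

\section{Isomorphisms: special cases}\label{s:special}

\subsection{ICC groups: regular representations}

\begin{theorem}\label{t:iso}
Let $G$, $p$, $H$ and $\mr$ be as in Theorem~\ref{t:main}, and suppose that $\sigma^\mr$ is a norm on $C_c(H)$. If $B^\mr(H)$ and $F^p_\lambda(G)$ are isomorphic Banach algebras, then $H$ is discrete and isomorphic to $G$. The isomorphism of groups can be chosen to carry $\sigma^\mr$ to a norm equivalent to that of $F^p_\lambda(G)$.

In particular, if $F^q_\lambda(H)\cong F^p_\lambda(G)$ for some $1\leq q<\infty$, then $H\cong G$ and $q\in\{p,p'\}$.
\end{theorem}

\begin{proof}
Write an isomorphism $\Phi$ in the form \eqref{e:form}. The kernel of $\delta$ is open. If it were non-trivial, it would support a non-zero $f\in C_c(H)$ with $\int f\chi=0$, and then $\Phi(f)=0$. This is impossible, so $H$ is discrete and $\delta$ is an isomorphism. Multiplication of coefficients by a character of $G$ is isometric on $F^p_\lambda(G)$, since it is conjugation by a diagonal isometry. The equivalence of the norms thus follows from \eqref{e:form}.

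To recover the exponent, we use the Rudin--Shapiro recursion. Put $P_0=Q_0=1$ and
\[
P_{n+1}=P_n+g_nQ_n,\qquad Q_{n+1}=P_n-g_nQ_n,
\]
where $g_n\in G$ moves the common support of $P_n$ and $Q_n$ off itself. Then $P_n$ has $2^n$ non-zero coefficients, all equal to $\pm1$, and $P_n^*P_n+Q_n^*Q_n=2^{n+1}$. Its norm as a convolution operator is therefore at most $2^{(n+1)/2}$ on $\ell^2(G)$, and equal to $2^n$ on $\ell^1(G)$ and $\ell^\infty(G)$.

Put $s=\min(q,q')$. By the Riesz--Thorin theorem, the norm of $P_n$ in $F^q_\lambda(G)$ is at most $\sqrt2\,2^{n/s}$. It is at least $\norm{P_n}_s=2^{n/s}$. The same estimates hold in $F^p_\lambda(G)$ with $r$ in place of $s$, so equivalence of the norms forces $s=r$.
\end{proof}

\begin{remark}
For $p=1$, the element $a$ in \eqref{e:form} lies in $\ell^1(G)$. Every automorphism of $\ell^1(G)$, for $G$ ICC, is thus the product of an inner automorphism and an isometric one.

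For $p=2$, Theorem~\ref{t:iso} is false. The ICC groups $(\mathbb Z/4)\wr\mathbb Z$ and $(\mathbb Z/2)^2\wr\mathbb Z$ have different abelianizations, but both reduced $C^*$-algebras are the crossed product of the full shift on four symbols.
\end{remark}

\subsection{ICC groups: classes of Banach spaces}

Recall that a group is Hopfian if each of its surjective endomorphisms is injective. This is the case for every finitely generated residually finite group. The next result applies, for instance, to the class of all $L^p$-spaces for a fixed $p\neq2$, and to the class of all reflexive spaces.

\begin{corol}\label{c:full}
Let $\mathcal X$ be a class of Banach spaces that contains $\ell^p$ for some $1\leq p<\infty$, $p\neq2$. Let $G$ and $H$ be countably infinite ICC groups such that $B_{\mathcal X}(G)\cong B_{\mathcal X}(H)$. Then each of $G$ and $H$ is a quotient of the other. If one of them is Hopfian, then $G\cong H$.
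\end{corol}

\begin{proof}
The regular representation gives a contractive homomorphism from $B_{\mathcal X}(G)$ to $F^p_\lambda(G)$ with dense range. Composing it with an isomorphism from $B_{\mathcal X}(H)$ and applying Theorem~\ref{t:main}, we obtain a surjection $H\to G$. By symmetry there is also a surjection $G\to H$. If $G$, say, is Hopfian, then the composition $G\to H\to G$ is injective, so $G\to H$ is an isomorphism.
\end{proof}

\subsection{Finite conjugacy classes: $\ell^1$-algebras}

When $\Delta(G)$ is non-trivial, an almost periodic pair need not be invertible. For $p=1$ we can use the whole family in Theorem~\ref{t:ap} instead, because the identity in \eqref{e:sums} then holds in norm.

\begin{theorem}\label{t:l1}
Let $G$ be a countably infinite group without non-trivial finite normal subgroups, and let $C$ be the centralizer of $\Delta(G)$ in $G$. Let $H$ be a discrete group such that $\ell^1(H)\cong\ell^1(G)$. Then $H$ has a normal subgroup $H_0$ such that
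\[
H_0\cong C\qquad\text{and}\qquad H/H_0\cong G/C.
\]
In particular, $H\cong G$ if $\Delta(G)$ is central, and $G$ and $H$ have isomorphic subgroups of the same finite index if $\Delta(G)$ is finitely generated.
\end{theorem}

\begin{proof}
Put $N=\Delta(G)$. This is a torsion-free abelian group, so $N\subset C$ and $\widehat N$ is connected. Let $u_h$ be the image of $h$ under an isomorphism $\ell^1(H)\to\ell^1(G)$. Then $u$ is a bounded representation whose linear span is dense, so it is total. Take pairs $(a_j,b_j)$ with gauges $\gamma_j$ as in Theorem~\ref{t:ap}, omitting those with $a_j=0$. All sums below converge absolutely in $\ell^1(G)$, by \eqref{e:sums}.

\emph{The gauges.} Let $\gamma$ be a right gauge for some $a\neq0$. Since $a=\sum_ja_jb_ja$, we have $(b_ja)(s)\neq0$ for some $j$ and $s$. By Lemma~\ref{l:sync}, $\gamma_js\sim\gamma$. Hence $\gamma$ is a gauge for $(a,s^{-1}b_j)$, and $\tau(s^{-1}b_ja)\neq0$. Corollary~\ref{c:stab} shows that the class of $\gamma$ has stabilizer $N$. We have also found that this class lies in the $G$-orbit of the class of some $\gamma_j$.

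Replacing each $(a_j,b_j)$ by a $G$-translate, we may assume that $\gamma_i\sim\gamma_j$ whenever their classes lie in the same orbit. Consider the matrix $E=(b_ia_j)_{i,j}$. Its entries are absolutely summable, and $E^2=E$. By Lemma~\ref{l:sync}, $E_{ij}=0$ unless $\gamma_i\sim\gamma_j$, and all entries lie in $\ell^1(N)$. Thus $E$ is block diagonal, with one block for each class.

Evaluating a block at a character $\theta\in\widehat N$ gives a trace class idempotent. Its rank equals its trace, which is continuous in $\theta$ and therefore constant. Integration over $\widehat N$ shows that this rank is the sum of $\tau(b_ja_j)$ over the block, so the ranks of the blocks add up to $1$. No block is zero, because $\sum_ia_iE_{ij}=a_j\neq0$.

Consequently there is just one block. It has rank one at every $\theta$, and $\tr E:=\sum_jE_{jj}=1$ in $\ell^1(N)$. We may use one gauge $\gamma$ for all pairs, and every right gauge for a non-zero element is equivalent to $\gamma g$ for some $g\in G$.

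\emph{The quotient.} Let $k\in H$. The map $h\mapsto\gamma(hk)$ is a right gauge for each $u_ka_j$, so it is equivalent to $\gamma g_k$ for some $g_k\in G$. By Lemma~\ref{l:sync}, the entries of
\[
U_k=(b_iu_ka_j)_{i,j}
\]
are supported in $Ng_k$. We have $U_kU_l=U_{kl}$ and $U_e=E$, so no $U_k$ is zero. Hence $\bar\delta(k)=Ng_k$ defines a homomorphism $\bar\delta:H\to G/N$.

Since the $u_k$ span a dense subspace, $b_ixa_j$ is supported in the preimage of $\bar\delta(H)$ for every $x\in\ell^1(G)$. Choose $i$ and $j$ such that $E_{ij}$ is non-zero at the trivial character. For $g\in G$ and $x=a_jgb_i$, the element $b_ixa_j=E_{ij}gE_{ij}$ is supported in $Ng$, and the sum of its coefficients is non-zero. Thus $\bar\delta$ is surjective. With $H_0=\bar\delta^{-1}(C/N)$, we obtain $H/H_0\cong G/C$.

\emph{The subgroup.} Let $k\in H_0$. Then $g_k$ commutes with $\ell^1(N)$, so $V=U_kg_k^{-1}$ is a matrix over $\ell^1(N)$ with $EVE=V$. Since $E$ has rank one at every character, $V=(\tr V)E$. Therefore
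\[
U_k=Ev_k,\qquad\text{where}\quad v_k=\sum_jb_ju_ka_j\in\ell^1(N)g_k,\quad\norm{v_k}_1\leq\kappa^3.
\]
Taking traces in $U_kU_l=U_{kl}$ shows that $v_kv_l=v_{kl}$ for $k,l\in H_0$, and $v_e=1$.

Write $v_k=cg_k$ with $c\in\ell^1(N)$. Then $c$ is invertible and $c^n=v_{k^n}g_k^{-n}$ is bounded for $n\in\mathbb Z$. By Theorem~\ref{t:bh}, $v_k=\chi(k)\delta(k)$ for homomorphisms $\chi:H_0\to\T$ and $\delta:H_0\to C$. Moreover,
\[
u_k=\sum_{i,j}a_i(U_k)_{ij}b_j=\chi(k)\sum_ja_j\delta(k)b_j\qquad(k\in H_0).
\]
If $\delta(k)=e$, then $u_k=\chi(k)u_e$, and so $k=e$. Thus $\delta$ is injective.

For surjectivity, put $\Psi(x)=\sum_jb_jxa_j$. If $k\in H_0$, then $\Psi(u_k)$ is supported in $\delta(H_0)$, and if $k\notin H_0$, then it is supported outside $C$. By density, $\Psi(x)$ vanishes on $C\setminus\delta(H_0)$ for every $x\in\ell^1(G)$. On the other hand, for $g\in C$,
\[
\Psi\Big(\sum_ia_igb_i\Big)=\sum_{i,j}E_{ji}\,g\,E_{ij}=(\tr E^2)\,g=g.
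\]
Hence $\delta(H_0)=C$.

The final statements follow because $C=G$ if $N$ is central, and $C$ has finite index if $N$ is finitely generated.
\end{proof}

A group has \emph{unique roots} if $x^n=y^n$, with $n\geq1$, implies $x=y$. Torsion-free nilpotent groups and bi-orderable groups have this property.

\begin{corol}
Let $G$ be a countably infinite group with unique roots, and let $H$ be a discrete group. If $\ell^1(H)\cong\ell^1(G)$, then $H\cong G$.
\end{corol}

\begin{proof}
The group $G$ is torsion-free. If $s\in\Delta(G)$ and $g\in G$, then some power $g^n$ with $n\geq1$ commutes with $s$. Hence $(sgs^{-1})^n=g^n$, and so $sgs^{-1}=g$. Thus $\Delta(G)$ is central, and Theorem~\ref{t:l1} applies.
\end{proof}

\end{document}
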